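\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\Bignorm}[1]{\Bigl\Vert#1\Bigr\Vert}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Ergodic averages over sets]{Pointwise Convergence for Ergodic Averages over Sets in Arbitrary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a locally compact second countable group, not necessarily amenable. We construct by random selection an increasing sequence of compact sets exhausting $G$, whose uniform averages converge almost everywhere to the ergodic projection for every probability measure preserving action and every $f\in L^1$. If $G$ is countable, the sets can be taken to be the balls of a proper invariant metric. If moreover $G$ has unbounded exponent, its elements can be listed without repetition so that $\frac1N\sum_{n=1}^N f(g_nx)$ converges along all $N$. This extends the existence part of a theorem of Lindenstrauss to all groups.
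\end{abstract}

\maketitle

\section{Introduction}\label{1}

Birkhoff's theorem of 1931 recovers the space mean of an integrable function from its averages over long pieces of a single orbit. When a group $G$ with left Haar measure $m$ acts on a probability space, a piece of orbit is described by a set $F\subset G$, and the corresponding average is
\begin{equation}\label{1Av}
A_Ff(x)=\frac1{m(F)}\int_F f(g^{-1}x)\,dm(g).
\end{equation}
The first task in extending the theorem to $G$ is to find sets $F_k$, independent of the action, for which $A_{F_k}f$ converges almost everywhere to the ergodic projection of $f$.
\smallskip

For amenable groups, the candidates are F{\o}lner sets. After contributions by Wiener, Calder\'on, Tempelman and others (see \cite{Te,Ne}), Lindenstrauss \cite{Li} proved that every F{\o}lner sequence has a subsequence along which convergence holds for all $f\in L^1$. Thus every amenable group has a suitable sequence of sets.
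\smallskip

Outside the amenable class, results on sets rely on special structure. On free groups, averages over spheres of even radius converge in $L^p$, $p>1$, by Nevo and Stein \cite{NS}, and in $L\log L$ by Bufetov \cite{Bu}, while Tao \cite{Ta} showed that they may diverge in $L^1$. For semisimple groups and their lattices we refer to \cite{Ne,GN}. The general constructions use weights. For instance, the Ces\`aro means of the convolution powers of a generating probability measure satisfy the pointwise theorem in $L^1$ (see \cite{Os}), and Bowen and Nevo \cite{BN} obtain weighted averages from amenable equivalence relations. See also \cite{LR} for mean convergence along sequences of group elements.
\smallskip

This leaves a basic existence problem. \emph{Does every locally compact second countable group admit a sequence of sets along which Birkhoff's theorem holds for all actions?} We have not found an answer in the literature for general groups, nor, in $L^1$, for free groups. The weights above cannot simply be dropped: on a free group, they are spread over many spheres of exponentially different sizes.
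\smallskip

Random selection is a natural way to turn weights into sets. On $\mathbb Z$, it was used for this purpose by Bourgain \cite{Bo}, and at the $L^1$ endpoint by LaVictoire \cite{La1}; see \cite{BCK,CLZ} for recent progress. Our starting point is the version of the method developed by Le Merdy and Zadeh \cite{LZ} for non-commutative $L^p$-spaces. They split a random average into its expectation and a fluctuation. Concentration and von Neumann's inequality bound the \emph{operator norm} of the fluctuation for all systems at once, and this bound is summable along lacunary times. The expectation is handled by an ergodic theorem for Dunford--Schwartz operators, and positivity takes care of the remaining times.
\smallskip

In this paper, we use that scheme to answer the question positively. Every locally compact second countable group has an increasing, exhausting sequence of compact sets for which the averages \eqref{1Av} satisfy a weak type $(1,1)$ maximal inequality and converge almost everywhere on $L^1$ (Theorem \ref{5Main}). In a countable group they can be the balls of a proper left-invariant metric. For countable groups of unbounded exponent, and in particular for all those with an element of infinite order, we recover the exact form of Birkhoff's theorem: there is an enumeration $(g_n)_{n\ge1}$ of $G$ such that
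$$
\frac1N\sum_{n=1}^N f(g_nx)
$$
converges almost everywhere as $N\to\infty$, for every action and every $f\in L^1$ (Theorem \ref{5Enum}). We also show that Tao's counterexample disappears along a fixed subsequence of radii (Corollary \ref{5Free}). Our sets have no prescribed geometry, and we do not address the convergence of balls of a given word metric.
\smallskip

Two ingredients have to be added to the scheme of \cite{LZ}. First, von Neumann's inequality is not available, and random signs need not produce any cancellation. We therefore take many independent samples of the same measure, place them in disjoint translates, and estimate their Gram operator. Second, norm estimates alone do not reach $L^1$. We combine the truncation by height used in \cite{UZ,La1} with a substitute for optional stopping, valid for symmetric Markov operators. The outcome is a subsequence principle on all countable groups. For $\mathbb Z$, this principle is due to LaVictoire \cite{La2}.
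\smallskip

Section \ref{2} contains the notation and the elementary estimates that we need. The random model is introduced in Section \ref{3}, where the fluctuation is controlled. In Section \ref{4}, we deduce that every infinite countable group has finite sets which are almost invariant in operator norm. Section \ref{5} is devoted to the maximal inequality and to the pointwise theorems.

\section{Preliminaries on group averages}\label{2}

Let $G$ be a locally compact second countable group with identity $e$ and left Haar measure $m$. We fix a countable dense subgroup $\Gamma$, regarded as a discrete group. If $G$ is countable, then $\Gamma=G$.

We write the convolution of $a,b\in\ell^1(\Gamma)$ as $ab$, and set $a^*(g)=\overline{a(g^{-1})}$. An element $g\in\Gamma$ is identified with its Dirac mass, and $1$ is the Dirac mass at $e$. For a finite non-empty set $B\subset\Gamma$, we put $u_B=\one_B/|B|$. A unitary representation $\pi$ of $\Gamma$ extends to $\ell^1(\Gamma)$ by $\pi(a)=\sum_g a(g)\pi(g)$. The norm of the full group $C^*$-algebra is
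$$
\norm a_*=\sup_\pi\norm{\pi(a)}.
$$
It is submultiplicative, and $\norm{a^*}_*=\norm a_*\le\norm a_1$. The trivial representation gives
\begin{equation}\label{2Triv}
\Bigl|\sum_g a(g)\Bigr|\le\norm a_*.
\end{equation}

By an \emph{action} we mean a Borel measure preserving action on a standard probability space $(X,\lambda)$. We write $(gf)(x)=f(g^{-1}x)$ and $af=\sum_g a(g)\,gf$, so that $\norm{af}_2\le\norm a_*\norm f_2$. The conditional expectation onto the invariant functions is denoted by $Q$. Since the representation of $G$ on $L^2(X)$ is strongly continuous, $G$ and $\Gamma$ have the same $Q$.

Given a finite set $K\subset\Gamma$ and $\delta>0$, we call a probability measure $\mu$ on $\Gamma$ \emph{$(K,\delta)$-invariant} if
$$
\norm{\mu(1-g)}_*\le\delta,\qquad g\in K.
$$
In that case $\theta\mu$ is also $(K,\delta)$-invariant for every probability measure $\theta$. With $\norm{\cdot}_1$ in place of $\norm{\cdot}_*$, this would be the Reiter condition for amenability. The weaker condition can be met in every group, as we now recall.

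Fix a symmetric probability measure $P$ on $\Gamma$ with full support, and set
$$
\nu_n=\frac1n\sum_{j=0}^{n-1}P^j,\qquad n\ge1.
$$
In any action, $P$ is a positive contraction on $L^1$ and $L^\infty$. Hence Hopf's maximal inequality \cite[Chapter 1]{Kr} gives
\begin{equation}\label{2Hopf}
\lambda\bigl\{\sup_n\nu_nf>t\bigr\}\le t^{-1}\norm f_1,\qquad f\ge0,\ t>0.
\end{equation}
We will also use the following identity, valid for any symmetric probability measure $P$, any unitary representation $\pi$ and any vector $\xi$:
\begin{equation}\label{2Dir}
\sum_gP(g)\norm{\xi-\pi(g)\xi}^2=2\langle\xi-\pi(P)\xi,\xi\rangle.
\end{equation}

\begin{lemma}\label{2Nu}
\begin{itemize}
\item[(i)] For $g\in\Gamma$, both $\norm{(1-g)\nu_n}_*$ and $\norm{\nu_n(1-g)}_*$ are at most $2(nP(g))^{-1/2}$.
\item[(ii)] If $l\le n$, then $\norm{\nu_n\nu_l-\nu_n}_1\le l/n$ and $\nu_n^2\nu_l\le3\nu_{3n}$.
\item[(iii)] If $G$ is not compact and $C\subset G$ is compact, then $\sup_{g\in G}\nu_n(gC)\to0$ as $n\to\infty$.
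\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $(1-P)\nu_n=(1-P^n)/n$. Applying \eqref{2Dir} to $\pi(\nu_n)\xi$ gives
$$
P(g)\norm{\pi((1-g)\nu_n)\xi}^2\le\frac4n\norm\xi^2.
$$
The second estimate follows by taking adjoints.

(ii) The first estimate is obtained by averaging $\norm{\nu_nP^j-\nu_n}_1\le2j/n$ over $0\le j<l$. For the second, $\nu_n^2\nu_l$ is a combination of the $P^j$, $j<3n$, with coefficients between $0$ and $1/n$.

(iii) Let $\pi$ be the left regular representation on $L^2(G)$. By \eqref{2Dir}, a vector fixed by $\pi(P)$ is fixed by $\Gamma$, hence by $G$. It is therefore constant, and so it is zero. By the mean ergodic theorem, $\pi(\nu_n)\to0$ strongly. Take a compact set $U$ with $m(U)>0$ and put $W=C^{-1}U$. If $s\in gC$, then $gU\subset sW$. Thus $\pi(\nu_n)\one_W\ge\nu_n(gC)\one_{gU}$, and
$$
\nu_n(gC)^2\,m(U)\le\norm{\pi(\nu_n)\one_W}_2^2\longrightarrow0.\qedhere
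$$
\end{proof}

The next two inequalities are standard in operator space theory (see e.g. \cite{Pi}). They take over the role played by von Neumann's inequality in \cite{LZ}.

\begin{lemma}\label{2Row}
Let $(s_i)_{i\in I}$ and $(t_j)_{j\in J}$ be finite families in $\Gamma$.
\begin{itemize}
\item[(i)] For any $y_i\in\ell^1(\Gamma)$, we have $\norm{\sum_is_iy_i}_*\le|I|^{1/2}\norm{\sum_iy_i^*y_i}_*^{1/2}$.
\item[(ii)] For any scalar matrix $Z$, with operator norm $\norm Z$, we have
$$
\Bignorm{\sum_{i,j}Z_{ij}s_it_j}_*\le(|I||J|)^{1/2}\norm Z.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $\xi$ be a unit vector in a unitary representation $\pi$. By the Cauchy--Schwarz inequality,
$$
\Bignorm{\sum_i\pi(s_iy_i)\xi}^2\le|I|\sum_i\norm{\pi(y_i)\xi}^2=|I|\,\Bigl\langle\pi\Bigl(\sum_iy_i^*y_i\Bigr)\xi,\xi\Bigr\rangle.
$$
This proves (i). For (ii), take $y_i=\sum_jZ_{ij}t_j$ and note that
$$
\sum_i\norm{\pi(y_i)\xi}^2\le\norm Z^2\sum_j\norm{\pi(t_j)\xi}^2=\norm Z^2|J|.\qedhere
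$$
\end{proof}

\section{Random averaging sets}\label{3}

In this section, we attach to a finitely supported measure $\nu$ a random set made of many independent Bernoulli samples of $\nu$. We then bound the fluctuation of its indicator function in all unitary representations simultaneously. We assume that $G$ is not compact.

Fix non-empty sets $L\subset\Gamma$ and $U\subset G$, with $L$ finite and $U$ compact. A set $B\subset\Gamma$ is called \emph{$(L,U)$-separated} if the sets $LbU$, $b\in B$, are pairwise disjoint. Let $r\ge16$, and let $\nu$ be a probability measure on $\Gamma$, with finite support $S$, such that
\begin{equation}\label{3Small}
\nu(gUU^{-1})\le\frac1{4r^2|L|^2},\qquad g\in G.
\end{equation}
In particular, $r\nu(s)\le1$ for all $s$. Since $\Gamma$ is not contained in any compact subset of $G$, we can choose successively $x_1,x_2,\ldots\in\Gamma$ such that the sets $Lx_iSU$ are pairwise disjoint.

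Let $X_{i,s}$, for $i\ge1$ and $s\in S$, be independent Bernoulli variables with $\mathbb P(X_{i,s}=1)=r\nu(s)$. We set
$$
S_i=\{s\in S:X_{i,s}=1\},\qquad y_i=\one_{S_i}-r\nu.
$$
Let $I_M$ be the set of those $i\le M$ for which $x_iS_i$ is $(L,U)$-separated, and let
$$
B_M=\bigcup_{i\in I_M}x_iS_i,\qquad W_M=r|I_M|.
$$
Then $B_M$ is $(L,U)$-separated. When $I_M\neq\emptyset$, we have the decomposition
\begin{equation}\label{3Split}
\frac1{W_M}\one_{B_M}=\Bigl(\frac1{|I_M|}\sum_{i\in I_M}x_i\Bigr)\nu+\frac1{W_M}\sum_{i\in I_M}x_iy_i.
\end{equation}

\begin{proposition}\label{3Fluct}
Almost surely, for all sufficiently large $M$, we have $|I_M|\ge M/2$ and
$$
\frac1{W_M}\Bignorm{\sum_{i\in I_M}x_iy_i}_*\le2r^{-1/2}.
$$
\end{proposition}

\begin{proof}
If $Lx_isU$ meets $Lx_itU$, then $t\in x_i^{-1}L^{-1}Lx_is\,UU^{-1}$. For fixed $i$ and $s$, this set is a union of at most $|L|^2$ left translates of $UU^{-1}$. Its $\nu$-measure is therefore at most $1/(4r^2)$. Summing $r^2\nu(s)\nu(t)$ over such pairs $s\ne t$, we see that $x_iS_i$ fails to be separated with probability at most $1/4$. These events are independent, so Hoeffding's inequality gives
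$$
\mathbb P(|I_M|<M/2)\le e^{-M/8}.
$$

The coefficients of $y_i$ are centred and independent. Hence
$$
\mathbb E[y_i^*y_i]=v\cdot1,\qquad\text{where } v=\sum_{s\in S}{\rm Var}(X_{i,s})\le r.
$$
The elements $y_i^*y_i$ are independent and supported in $S^{-1}S$, and their coefficients are bounded by $|S|$. Applying Hoeffding's inequality to each coefficient, we find $c=c(S,r)>0$ such that
$$
\mathbb P\Bigl(\Bignorm{\sum_{i=1}^M(y_i^*y_i-v\cdot1)}_1>rM\Bigr)\le2|S|^2e^{-cM}.
$$
By the Borel--Cantelli lemma, almost surely neither event occurs for large $M$. Each $y_i^*y_i$ is a positive operator in every representation, so for such $M$,
$$
\Bignorm{\sum_{i\in I_M}y_i^*y_i}_*\le\Bignorm{\sum_{i=1}^My_i^*y_i}_*\le2rM\le4r|I_M|.
$$
Lemma \ref{2Row}, (i), gives the result.
\end{proof}

\begin{remark}
A single sample would not suffice. If $s_1,\ldots,s_r$ freely generate a free subgroup, every choice of signs defines a character of that subgroup. Inducing this character to $\Gamma$ shows that $\norm{\sum_j\pm s_j}_*=r$.
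\end{remark}

\section{Almost invariance in norm}\label{4}

We now show that the measures $\nu_n$ can be replaced by uniform measures on sets without losing their almost invariance. In a countable group, a second random selection makes the sets symmetric.

\begin{proposition}\label{4Sets}
Assume that $G$ is not compact, and let $L,U$ be as in Section \ref{3}. For every finite $K\subset\Gamma$ and every $\delta>0$, there exist arbitrarily large finite $(L,U)$-separated sets $B\subset\Gamma$ such that $u_B$ is $(K,\delta)$-invariant.
\end{proposition}

\begin{proof}
Choose $r\ge16$ with $8r^{-1/2}\le\delta/2$. By Lemma \ref{2Nu}, for large $n$ the measure $\nu_n$ is $(K,\delta/8)$-invariant and satisfies \eqref{3Small} with half the stated bound. Let $\nu$ be the normalised restriction of $\nu_n$ to a finite set, large enough that $\nu\le2\nu_n$ and $\norm{\nu-\nu_n}_1\le\delta/16$. Then $\nu$ is $(K,\delta/4)$-invariant and satisfies \eqref{3Small}.

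Take an outcome and a large $M$ as in Proposition \ref{3Fluct}. By \eqref{2Triv} and \eqref{3Split}, we have $|B_M|\ge W_M/2\ge rM/4$. For $g\in K$, \eqref{3Split} now yields
$$
\norm{u_{B_M}(1-g)}_*\le2\bigl(\delta/4+4r^{-1/2}\bigr)\le\delta.\qedhere
$$
\end{proof}

\begin{proposition}\label{4Sym}
Assume that $G$ is countably infinite. For every finite $K\subset G$ and every $\delta>0$, there exist arbitrarily large finite sets $E=E^{-1}$ such that $u_E$ is $(K,\delta)$-invariant.
\end{proposition}

\begin{proof}
Let $\eta=\min\{1/16,\delta/34\}$. Applying Proposition \ref{4Sets} twice, we find sets $B_1,B_2$ such that $u_{B_1}$ and $u_{B_2}$ are $(K,\eta)$-invariant, $|B_2|\ge|B_1|\ge\eta^{-2}$, and $B_2$ is $(B_1^{-1},\{e\})$-separated. The set $B_2$ may be as large as we wish. The products $b_1^{-1}b_2$, with $b_i\in B_i$, are all distinct. Thus $A=B_1^{-1}B_2$ satisfies
$$
u_A=u_{B_1}^*u_{B_2},\qquad u_{A^{-1}}=u_{B_2}^*u_{B_1},
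$$
and both measures are $(K,\eta)$-invariant.

The set $A_0=A\setminus A^{-1}$ is disjoint from its inverse. Let $(\varepsilon_g)_{g\in A_0}$ be independent uniform signs, and put
$$
E=(A\cap A^{-1})\cup\bigcup_{g\in A_0,\ \varepsilon_g=1}\{g,g^{-1}\},\qquad z=\sum_{g\in A_0}\varepsilon_g\,g.
$$
Then $E=E^{-1}$ and
\begin{equation}\label{4Split}
\one_E=\tfrac12(\one_A+\one_{A^{-1}})+\tfrac12(z+z^*).
\end{equation}
We may write $z=\sum Z_{b_1b_2}b_1^{-1}b_2$, where the entries of $Z$ are independent and each is either zero or a uniform sign.

The unit spheres of $\mathbb R^{B_1}$ and $\mathbb R^{B_2}$ have $\frac14$-nets with at most $9^{|B_2|}$ points each, and $\norm Z$ is at most twice the maximum of $\langle Z\xi,\zeta\rangle$ over these nets \cite[Section 4.4]{Ve}. For fixed unit vectors, Hoeffding's inequality gives $\mathbb P(\langle Z\xi,\zeta\rangle>t)\le e^{-t^2/2}$. Take $t=4|B_2|^{1/2}$. Since $81e^{-8}<1$, some choice of signs satisfies $\norm Z\le8|B_2|^{1/2}$. For this choice, Lemma \ref{2Row}, (ii), gives
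$$
\norm z_*\le8|A||B_1|^{-1/2}\le8\eta|A|.
$$
By \eqref{2Triv} and \eqref{4Split}, we have $|E|\ge|A|/2$. Finally, \eqref{4Split} yields $\norm{u_E(1-g)}_*\le2(\eta+16\eta)\le\delta$ for $g\in K$.
\end{proof}

\section{Pointwise convergence}\label{5}

\subsection{Averages over sets}
The main result of the paper is the following. The averages $A_F$ are those of \eqref{1Av}.

\begin{theorem}\label{5Main}
Let $G$ be a locally compact second countable group. There exist compact sets $F_1\subset F_2\subset\cdots$ of positive Haar measure, eventually containing any given compact set, such that for every action of $G$ and every $f\in L^1(X)$, the following hold:
\begin{itemize}
\item[(1)] $\lambda\{\sup_k|A_{F_k}f|>t\}\le Ct^{-1}\norm f_1$ for all $t>0$, where $C$ is an absolute constant.
\item[(2)] $A_{F_k}f\to Qf$ almost everywhere and in $L^1(X)$.
\end{itemize}
If $G$ is countable, then $F_k$ can be taken to be the closed ball of radius $k$ about $e$ for a proper, left-invariant, integer-valued metric on $G$.
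\end{theorem}

We will choose the sets so that the $k$-th average is nearly unchanged when composed with some $\nu_{n_k}$, while $\nu_{n_{k+1}}$ is nearly invariant under all the group elements used at step $k$. The functions $\nu_{n_k}f$ then behave enough like a reversed martingale to give a weak type estimate. With Theorem \ref{5Enum} in view, we allow an additional maximal operator at each step.

A finite non-empty family $\Theta$ of finitely supported probability measures on $\Gamma$ is called \emph{admissible} if, in every action of $\Gamma$, the operator $M_\Theta f=\max_{\theta\in\Theta}\theta|f|$ satisfies
\begin{equation}\label{5Adm}
\lambda\{M_\Theta f>t\}\le t^{-1}\norm f_1,\qquad t>0.
\end{equation}
The family $\{1\}$ is admissible. By the maximal ergodic theorem, so is
\begin{equation}\label{5Cyc}
\Bigl\{\frac1T(c+c^2+\cdots+c^T):1\le T\le N\Bigr\}
\end{equation}
for any $c\in\Gamma$ and $N\ge1$. Applying \eqref{5Adm} to $|f|\one_{\{|f|>t/2\}}$ at height $t/2$ gives
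\begin{equation}\label{5Weak2}
\lambda\{M_\Theta f>t\}\le4t^{-2}\norm f_2^2.
\end{equation}

Consider a sequence of pairs $(\mu_k,\Theta_k)_{k\ge1}$, where $\mu_k$ is a finitely supported probability measure and $\Theta_k$ is admissible. Let $D_k$ be the union of the supports of the $\theta\mu_k$, $\theta\in\Theta_k$, and let $D_0=\emptyset$. By analogy with \cite{Li}, we call the sequence \emph{tempered} if there are numbers $1=H_0\le H_1\le\cdots$ and integers $1=n_0\le n_1\le\cdots$ such that, for all $k\ge1$,
\begin{gather}
H_k\ge2^k|D_{k-1}|,\qquad n_k\ge2^kn_{k-1},\label{T1}\\
\sum_{g\in D_{k-1}}\norm{(1-g)\nu_{n_k}}_*^2\le2^{-k}H_k^{-1},\label{T2}\\
\norm{\mu_k-\mu_k\nu_{n_k}}_*^2\le2^{-k}H_k^{-1}.\label{T3}
\end{gather}
Such sequences can be built one term at a time.

\begin{lemma}\label{5Next}
Suppose that $\mu_l,\Theta_l,H_l,n_l$ are given for $l<k$. Then there exist $H_k\ge H_{k-1}$ and $n_k$ satisfying \eqref{T1} and \eqref{T2}, a finite set $K$ and $\delta>0$, such that \eqref{T3} holds for every $(K,\delta)$-invariant $\mu_k$.
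\end{lemma}

\begin{proof}
Choose $H_k$ first, and then $n_k$ by Lemma \ref{2Nu}, (i). Define $\delta$ by $9\delta^2=2^{-k}H_k^{-1}$, and take $K$ with $\nu_{n_k}(K)\ge1-\delta$. Then
$$
\norm{\mu_k-\mu_k\nu_{n_k}}_*\le\sum_g\nu_{n_k}(g)\norm{\mu_k(1-g)}_*\le3\delta.\qedhere
$$
\end{proof}

Note that $\Theta_k$ may be chosen after $\mu_k$, and need only be admissible. The next lemma is our substitute for optional stopping.

\begin{lemma}\label{5Stop}
Let $V$ be a symmetric probability measure on $\Gamma$, and let $h\in L^1(X)$ be non-negative. Then
$$
\int_{\{V^2h\le1/2\}}(h-1)_+\,d\lambda\le2\int(h-1)_+\,d\lambda-2\int(Vh-1)_+\,d\lambda.
$$
\end{lemma}

\begin{proof}
Let $\varphi=(h-1)_+$ and $E=\{Vh>1\}$. By positivity and symmetry of $V$,
$$
\int(Vh-1)_+\,d\lambda=\int_EV(h-1)\,d\lambda\le\int_EV\varphi\,d\lambda=\int\varphi\,V\one_E\,d\lambda.
$$
Since $\one_E\le Vh$, we have $V\one_E\le\min\{1,V^2h\}$. Hence $1-V\one_E$ is non-negative everywhere, and at least $1/2$ on $\{V^2h\le1/2\}$. The result follows.
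\end{proof}

\begin{proposition}\label{5Temp}
Let $(\mu_k,\Theta_k)_{k\ge1}$ be tempered, and write $M_k=M_{\Theta_k}$. For every action of $\Gamma$ and every $f\in L^1(X)$, we have
\begin{equation}\label{5Max}
\lambda\bigl\{\sup_kM_k(\mu_kf)>t\bigr\}\le124\,t^{-1}\norm f_1,\qquad t>0,
\end{equation}
and
\begin{equation}\label{5CV}
\max_{\theta\in\Theta_k}|\theta\mu_kf-Qf|\longrightarrow0\quad\text{almost everywhere}.
\end{equation}
\end{proposition}

\begin{proof}
To prove \eqref{5Max}, we may assume that $f\ge0$ and $t=4$. Set
$$
f_k=f\one_{\{f\le H_k\}},\qquad h_k=\nu_{n_k}f_k,\qquad V_k=\nu_{n_{k+1}},\qquad w_k=V_k^2h_k.
$$
We have $\sum_k\norm{f_{k+1}-f_k}_1\le\norm f_1$ and $\norm{h_k}_2^2\le\norm{f_k}_2^2\le H_k\norm f_1$. Further, let
$$
\varphi_k=(h_k-1)_+,\qquad\varphi_k'=\varphi_k\one_{\{w_k\le1/2\}},\qquad\varphi_k''=\varphi_k\one_{\{w_k>1/2\}}.
$$
Since $h_k\le1+\varphi_k'+\varphi_k''$, we have
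\begin{align*}
M_k(\mu_kf)\le{}&1+M_k\bigl(\mu_k(f-f_{k+1})\bigr)+M_k\bigl(\mu_k(f_{k+1}-f_k)\bigr)\\
&+M_k\bigl(\mu_k(f_k-h_k)\bigr)+M_k(\mu_k\varphi_k')+M_k(\mu_k\varphi_k'').
\end{align*}
We show that outside a set of measure at most $31\norm f_1$, and for all $k$, the first and last of the five maximal terms vanish and the other three are at most $1$.

The first term vanishes outside the union of $|D_k|$ translates of $\{f>H_{k+1}\}$. By \eqref{T1}, these sets have total measure at most
$$
\sum_k|D_k|H_{k+1}^{-1}\norm f_1\le\tfrac12\norm f_1.
$$
For the second term, \eqref{5Adm} gives
$$
\sum_k\lambda\bigl\{M_k\bigl(\mu_k(f_{k+1}-f_k)\bigr)>1\bigr\}\le\sum_k\norm{f_{k+1}-f_k}_1\le\norm f_1.
$$
For the third, \eqref{T3} implies $\norm{\mu_k(f_k-h_k)}_2^2\le2^{-k}\norm f_1$. Hence, by \eqref{5Weak2},
$$
\sum_k\lambda\bigl\{M_k\bigl(\mu_k(f_k-h_k)\bigr)>1\bigr\}\le4\norm f_1.
$$

We turn to the fourth term. By Lemma \ref{2Nu}, (ii), and \eqref{T1},
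$$
\norm{h_{k+1}-V_kh_k}_1\le\norm{f_{k+1}-f_k}_1+2^{-k-1}\norm f_1.
$$
The function $s\mapsto(s-1)_+$ is $1$-Lipschitz, so Lemma \ref{5Stop} yields
$$
\norm{\varphi_k'}_1\le2\bigl(\norm{\varphi_k}_1-\norm{\varphi_{k+1}}_1+\norm{f_{k+1}-f_k}_1+2^{-k-1}\norm f_1\bigr).
$$
The first difference telescopes, and $\norm{\varphi_1}_1\le\norm f_1$. Using \eqref{5Adm}, we obtain
$$
\sum_k\lambda\{M_k(\mu_k\varphi_k')>1\}\le\sum_k\norm{\varphi_k'}_1\le5\norm f_1.
$$

Finally, if the fifth term is non-zero at $x$, then $(gw_k)(x)>1/2$ for some $g\in D_k$. Thus either $w_k(x)>1/4$, or $|w_k-gw_k|(x)>1/4$ for some $g\in D_k$. By Lemma \ref{2Nu}, (ii),
$$
w_k\le V_k^2\nu_{n_k}f\le3\sup_n\nu_nf.
$$
So the first alternative confines $x$ to the set $\{\sup_n\nu_nf>1/12\}$. This set does not depend on $k$, and its measure is at most $12\norm f_1$ by \eqref{2Hopf}. By Chebyshev's inequality and \eqref{T2}, the second alternative holds for some $k$ only on a set of measure at most
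$$
16\sum_k\sum_{g\in D_k}\norm{(1-g)V_k}_*^2\norm{h_k}_2^2\le16\sum_k2^{-k-1}\norm f_1=8\norm f_1.
$$
Since $\frac12+1+4+5+12+8<31$, this proves \eqref{5Max}.

Property \eqref{5CV} is clear when $f$ is invariant. Suppose that $f=h-gh$, with $h\in L^2(X)$ and $g\in\Gamma$, so that $Qf=0$. By \eqref{T1}, \eqref{T3} and Lemma \ref{2Nu}, (i),
$$
\norm{\mu_k(1-g)}_*\le2\norm{\mu_k-\mu_k\nu_{n_k}}_*+\norm{\nu_{n_k}(1-g)}_*\le2^{1-k/2}\bigl(1+P(g)^{-1/2}\bigr).
$$
Hence $\sum_k\norm{\mu_kf}_2^2<\infty$. By \eqref{5Weak2} and the Borel--Cantelli lemma, $M_k(\mu_kf)\to0$ almost everywhere. Functions of these two kinds span a dense subspace of $L^2(X)$, and so of $L^1(X)$. By \eqref{5Max} and the $L^1$-contractivity of $Q$, property \eqref{5CV} extends to all of $L^1(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{5Main}]
If $G$ is compact, take $F_k=G$, and use the discrete metric if $G$ is finite. Assume from now on that $G$ is not compact. Let $U$ be a compact neighbourhood of $e$, and let $C_1\subset C_2\subset\cdots$ be compact sets whose interiors cover $G$.

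Start with $F_0=\emptyset$. Given $F_{k-1}$, Lemma \ref{5Next} and Proposition \ref{4Sets} provide a finite $(\{e\},U)$-separated set $B_k\subset\Gamma$ such that $(u_{B_k},\{1\})$ is the next term of a tempered sequence and
$$
m(B_kU)=|B_k|\,m(U)\ge2^k\,m(F_{k-1}\cup C_k).
$$
We set $F_k=F_{k-1}\cup C_k\cup B_kU$.

Since the sets $bU$, $b\in B_k$, are disjoint and $m$ is left-invariant, we have $A_{B_kU}f=u_{B_k}A_Uf$. The normalised Haar measures of $F_k$ and $B_kU$ differ by at most $2^{1-k}$ in total variation norm. Consequently,
$$
\Bignorm{\sum_k|A_{F_k}f-u_{B_k}A_Uf|}_1\le2\norm f_1.
$$
Apply Proposition \ref{5Temp} to $A_Uf$, and note that $\norm{A_Uf}_1\le\norm f_1$ and $QA_Uf=Qf$. This gives (1) and the almost everywhere convergence in (2). Convergence in $L^1$ follows by dominated convergence when $f$ is bounded, and then by density.

Suppose now that $G=\{\gamma_1,\gamma_2,\ldots\}$ is countable. Start with $F_0=\{e\}$. Given $F_{k-1}$, let
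$$
F_k'=F_{k-1}F_{k-1}\cup\{\gamma_k,\gamma_k^{-1}\}.
$$
By Lemma \ref{5Next} and Proposition \ref{4Sym}, there is a symmetric set $E_k$ with $|E_k|\ge2^k|F_k'|$ such that $(u_{E_k},\{1\})$ is the next term of a tempered sequence. Put $F_k=F_k'\cup E_k$. The argument above, with $U=\{e\}$, again gives (1) and (2). The sets $F_k$ are finite, symmetric and increasing, and for $k,l\ge1$,
$$
F_kF_l\subset F_{\max\{k,l\}+1}\subset F_{k+l}.
$$
Therefore $d(g,h)=\min\{k\ge0:g^{-1}h\in F_k\}$ is a proper left-invariant metric, and its closed balls about $e$ are the $F_k$.
\end{proof}

\begin{remark}\label{5Sub}
Lemma \ref{5Next} and Proposition \ref{5Temp} contain the following subsequence principle. Let $(\mu_n)$ be finitely supported probability measures on a countable group, with $\norm{\mu_n(1-g)}_*\to0$ for every $g$. Then a subsequence, independent of the action, satisfies the weak type $(1,1)$ inequality and the pointwise ergodic theorem in $L^1$. For F{\o}lner sets this conclusion is in \cite{Li}. On $\mathbb Z$, the hypothesis says that $\widehat{\mu_n}\to0$ uniformly on compact subsets of $\mathbb T\setminus\{1\}$, and we recover the result of \cite{La2}.
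\end{remark}

The principle also applies to the averages in Tao's counterexample \cite{Ta}.

\begin{corollary}\label{5Free}
Let $\sigma_n$ be the uniform measure on the sphere of radius $n$ in the free group $\mathbb F_d$, $d\ge2$, and let $\Gamma$ be the subgroup of words of even length. There are integers $r_1<r_2<\cdots$ such that, for every action of $\mathbb F_d$ and every $f\in L^1(X)$, the averages $\sigma_{2r_k}f$ converge almost everywhere to the conditional expectation of $f$ onto the $\Gamma$-invariant functions.
\end{corollary}

\begin{proof}
We check the hypothesis of Remark \ref{5Sub} on $\Gamma$. By induction of representations, it suffices to consider unitary representations $\pi$ of $\mathbb F_d$. With $q=2d-1$, we have $\sigma_n=p_n(\sigma_1)$, where $p_0=1$, $p_1(t)=t$ and
$$
(q+1)tp_n=qp_{n+1}+p_{n-1}.
$$
For $-1<t<1$, both roots of $qz^2-(q+1)tz+1$ lie in the open unit disc. Hence $p_n\to0$ uniformly on compact subsets of $(-1,1)$. Also $|p_n|\le1$ on the spectrum of $\pi(\sigma_1)$. By the spectral theorem,
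$$
\norm{\pi(\sigma_{2n}(1-\sigma_1^2)\sigma_{2n})}\le\sup_{|t|\le1}\,(1-t^2)\min\{1,p_{2n}(t)^2\}\longrightarrow0.
$$
Applying \eqref{2Dir} with $\sigma_1^2$ in place of $P$ gives $\norm{(1-g)\sigma_{2n}}_*\to0$ for every word $g$ of length $2$. These words generate $\Gamma$, and $1-gh=(1-g)+g(1-h)$, so the same holds for all $g\in\Gamma$. It remains to take adjoints.
\end{proof}

\subsection{Enumerations}
The sets of Theorem \ref{5Main} grow very quickly. In this subsection, we add the elements of the group one at a time. Recall that a group has \emph{unbounded exponent} if there is no $n\ge1$ with $g^n=e$ for all $g$. Equivalently, it has cyclic subgroups of infinite or arbitrarily large finite order.

\begin{theorem}\label{5Enum}
Let $G$ be a countable group of unbounded exponent. There exist a bijection $n\mapsto g_n$ from $\{1,2,\ldots\}$ onto $G$ and a constant $C$ such that, for every action of $G$ and every $f\in L^1(X)$, the following hold:
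\begin{itemize}
\item[(1)] For all $t>0$,
$$
\lambda\Bigl\{x:\sup_{N\ge1}\frac1N\sum_{n=1}^N|f(g_nx)|>t\Bigr\}\le Ct^{-1}\norm f_1.
$$
\item[(2)] For almost every $x$,
$$
\frac1N\sum_{n=1}^Nf(g_nx)\longrightarrow Qf(x)\quad\text{as }N\to\infty.
$$
\end{itemize}
\end{theorem}

The list will consist of many translates of a set $B_1$, then many translates of a set $B_2$, and so on. The number of translates of $B_k$ must be large compared with $|B_{k+1}|$, so $B_{k+1}$ has to be chosen first. For this reason we build two interlaced tempered sequences. The following observation keeps the translates disjoint.

\begin{lemma}\label{5Avoid}
If $G$ has unbounded exponent, $D\subset G$ is finite and $N\ge1$, then there exists $c\in G$ such that $c^t\notin D$ for $1\le t\le N$.
\end{lemma}

\begin{proof}
In a cyclic group, an equation $c^t=d$ has at most $t$ solutions. So it suffices to choose $c$ in a cyclic subgroup with more than $N^2|D|$ elements.
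\end{proof}

\begin{proof}[Proof of Theorem \ref{5Enum}]
Since inversion is a bijection of $G$, it is enough to prove the statement for the functions $g_nf=f(g_n^{-1}\,\cdot\,)$. Fix an auxiliary enumeration of $G$. We construct finite sets $B_k$, admissible families $\Theta_k$, and lists $\Lambda_k$ without repetition, each extending the previous one. The pairs $(u_{B_k},\Theta_k)$ with $k$ odd will form a tempered sequence, and so will those with $k$ even.

Let $\Lambda_0$ be empty. Use Lemma \ref{5Next} and Proposition \ref{4Sets} to choose $B_1$ and $B_2$ as the first terms of the two sequences. At stage $k\ge1$, the sets $B_1,\ldots,B_{k+1}$ and the list $\Lambda_{k-1}$ are known. Put $N_k=2^k|B_{k+1}|$. By Lemma \ref{5Avoid}, there is $c_k\in G$ such that
$$
c_k^t\notin(B_k\cup\Lambda_{k-1})B_k^{-1},\qquad1\le t\le N_k.
$$
The \emph{blocks} $c_kB_k,c_k^2B_k,\ldots,c_k^{N_k}B_k$ are then pairwise disjoint and do not meet $\Lambda_{k-1}$. To form $\Lambda_k$, we append these blocks in this order, followed by the first element $\gamma_k$ of the auxiliary enumeration which has not yet appeared. Let $\Theta_k$ be the family \eqref{5Cyc} with $c=c_k$ and $N=N_k$. Finally, choose $B_{k+2}$ by Lemma \ref{5Next} and Proposition \ref{4Sets}, so that it continues the tempered sequence with the parity of $k$.

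The lists define an enumeration $(g_n)$ of $G$. If $Z_k$ denotes the length of $\Lambda_k$, then
\begin{equation}\label{5Length}
Z_k\ge2^k|B_{k+1}|,\qquad k\ge1.
\end{equation}
The sum of the elements of the first $T$ blocks of stage $k$ equals $T|B_k|\,\theta u_{B_k}$ for some $\theta\in\Theta_k$. For $Z_{k-1}<N\le Z_k$, the elements $g_1,\ldots,g_N$ consist of all the blocks of the earlier stages, some initial blocks of stage $k$, at most one incomplete block, and the $\gamma_l$ with $Z_l\le N$.

Let $f\ge0$, and set $f^\sharp=\sup_kM_{\Theta_k}(u_{B_k}f)$. Applying Proposition \ref{5Temp} to the two tempered sequences, we obtain $\lambda\{f^\sharp>t\}\le248\,t^{-1}\norm f_1$. By positivity, we may complete the incomplete block. This gives
$$
\frac1N\sum_{n=1}^Ng_nf\le\Bigl(1+\frac{|B_k|}N\Bigr)f^\sharp+\sum_{l\ge1}Z_l^{-1}\gamma_lf.
$$
By \eqref{5Length}, we have $|B_k|/N\le|B_1|$ for every $k$, and the last sum has $L^1$-norm at most $\norm f_1$. This proves (1).

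In view of (1), it suffices to prove (2) when $f$ is bounded and $Qf=0$. By \eqref{5CV}, the functions $\varepsilon_k=\max_{\theta\in\Theta_k}|\theta u_{B_k}f|$ tend to $0$ almost everywhere. For $Z_{k-1}<N\le Z_k$, the description above yields
$$
\Bigl|\frac1N\sum_{n=1}^Ng_nf\Bigr|\le\frac1N\sum_{l<k}N_l|B_l|\,\varepsilon_l+\varepsilon_k+\frac{|B_k|+k}N\,\norm f_\infty.
$$
Since $\sum_{l<k}N_l|B_l|\le N$, the first two terms on the right tend to $0$ wherever $\varepsilon_k\to0$. The third tends to $0$ by \eqref{5Length}.
\end{proof}

\begin{remark}
By Marcinkiewicz interpolation, the maximal operators in Theorems \ref{5Main} and \ref{5Enum} are bounded on $L^p(X)$ for $1<p\le\infty$. Theorem \ref{5Main} covers groups of bounded exponent, such as the infinite Burnside groups. We do not know whether Theorem \ref{5Enum} holds for all infinite groups of bounded exponent.
\end{remark}

\end{document}
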